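# Every isotropic monotone flat galaxy is a stable ground state

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider the flat Vlasov–Poisson system, which describes a razor-thin self-gravitating disk. We prove that every bounded steady state of finite mass and kinetic energy that is a nonincreasing function of the particle energy is orbitally stable under general planar perturbations. The estimate is quantitative and holds for all times along global weak solutions. Each such state is, up to translations, the unique global minimizer of the energy among its rearrangements, and there is exactly one such state for each distribution function. This extends the stability theorem of Fiřt and Rein from a class of energy–Casimir minimizers to all monotone isotropic equilibria, and removes its uniqueness hypothesis.

## 1. Introduction

### 1.1 Setting

The flat Vlasov–Poisson system for $f=f(t,x,v)\ge0$, with $x,v\in\mathbb R^2$, is
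$$
\partial_tf+v\cdot\nabla_xf+\nabla\psi_f\cdot\nabla_vf=0,\qquad \psi_f=\frac1{|x|}*\rho_f,\qquad \rho_f=\int f\,dv. \tag{1.1}
$$
The gravitational potential is $-\psi_f$. Put
$$
D(\rho,\sigma)=\iint\frac{\rho(x)\sigma(y)}{|x-y|}\,dx\,dy,\qquad D(\rho)=D(\rho,\rho),
$$
$$
K(f)=\frac12\iint|v|^2f\,dx\,dv,\qquad H(f)=K(f)-\frac12D(\rho_f).
$$
We use the two norms
$$
\|h\|_X=\|(1+|v|^2)h\|_1+\|h\|_{3/2},\qquad N(h)=\||v|^2h\|_1+\|\rho_{|h|}\|_{4/3}.
$$
By (2.1) and (2.2) below, $D(\rho_h)^{1/2}\le CN(h)\le C'\|h\|_X$. Let $X_+$ be the set of $f\ge0$ with $\|f\|_X<\infty$, and write $Q_y(x,v)=Q(x-y,v)$.

**Definition.** A *monotone equilibrium* is a nonzero $Q\in X_+\cap L^\infty$ such that
$$Q=F\big(\tfrac12|v|^2-\psi_Q(x)\big)\quad\text{a.e.}$$
for some nonincreasing $F:\mathbb R\to[0,\infty)$.

We assume no symmetry, continuity, strict monotonicity, compact support or minimizing property.

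For nonnegative $f,h\in L^1(\mathbb R^4)$, write $f\prec h$ if
$$\iint(f-s)_+\le\iint(h-s)_+\quad\text{for all }s\ge0 .$$
This is weak majorization. It holds in particular when $f$ and $h$ are equimeasurable.

A solution of (1.1) is *admissible* if, for all $t$ in its interval of existence,
$$
f(t)\in X_+,\qquad f(t)\prec f(0),\qquad H(f(t))\le H(f(0)). \tag{1.2}
$$
Compactly supported classical solutions are admissible. Every initial datum in $X_+\cap L^\infty$ has a global admissible weak solution. Global weak solutions are due to Dietz [9], and we include a construction giving (1.2) in Section 8.

### 1.2 Previous results

Rein [22] constructed flat steady states that are stable under axisymmetric planar perturbations.

Fiřt and Rein [13] removed the symmetry restriction on the perturbations. Their theorem concerns minimizers of $H(f)+\iint\Phi(f)$ at fixed mass. Here $\Phi\in C^1$ is strictly convex, $\Phi(0)=\Phi'(0)=0$, and
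$$
\Phi(f)\ge cf^{1+1/k}\ \text{ for large }f,\qquad \Phi(f)\le Cf^{1+1/k'}\ \text{ for small }f,\qquad 0<k,k'<1. \tag{1.3}
$$
It assumes that the minimizer is unique, or at least isolated, and that the perturbation has the same mass and $L^{1+1/k}$ norm. It gives no rate, and it is stated for classical solutions as long as they exist.

Fiřt [12] treated the Kuzmin disk, which corresponds to $k=2$. The energy–Casimir method was extended to disks with a halo by Fiřt, Rein and Seehafer [14], and to disks with a fixed central mass by Moreno [21]. To my knowledge, all previous nonlinear stability theorems for (1.1) concern minimizers of particular variational problems.

In three dimensions, Lemou, Méhats and Raphaël [18] proved orbital stability of all continuous, compactly supported spherical models $F(E)$ with $F'<0$ on the support. Lemou [17] made this quantitative. These results rest on a local minimizing property and on an Antonov inequality whose proof uses the Poisson equation. They do not apply to (1.1), whose field equation $(-\Delta)^{1/2}\psi=2\pi\rho$ is nonlocal. For minimizers in three-dimensional models, ways to avoid a uniqueness hypothesis appear in [19, 23].

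### 1.3 New results

**Theorem 1 (stability).** *Let $Q$ be any monotone equilibrium. There are a constant $C$ and a function $\omega$, depending only on $Q$, with $\omega(\delta)\to0$ as $\delta\to0$, such that the following holds. If $f$ is an admissible solution and $\delta=\|f(0)-Q\|_X\le1$, then for every $t$ there is $y(t)\in\mathbb R^2$ with*
$$
N\big(f(t)-Q_{y(t)}\big)\le C\sqrt\delta,\qquad \|f(t)-Q_{y(t)}\|_X\le\omega(\delta).
$$
*If $Q$ has compact support, then also $\|(1+|v|^2)(f(t)-Q_{y(t)})\|_1\le C\sqrt\delta$.*

**Theorem 2 (global minimality).** *Let $Q$ be a monotone equilibrium. There is $C$ such that every $g\in X_+$ with $g\prec Q$ satisfies $\Delta:=H(g)-H(Q)\ge0$ and, for some $y\in\mathbb R^2$,*
$$
N(g-Q_y)\le C\big(\sqrt\Delta+\Delta\big).
$$
*For every $Q$, the exponent $1/2$ is optimal.*

**Theorem 3 (classification).** *Let $h\in L^1\cap L^\infty(\mathbb R^4)$ be nonnegative and nonzero. Up to translations in $x$, there is exactly one monotone equilibrium equimeasurable with $h$. Its potential is radial about some point.*

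**Corollary 4.** *The stability theorem [13, Theorem 4.1] holds without the uniqueness hypothesis and without the constraint on $\|f(0)\|_{1+1/k}$.*

Theorem 1 covers the states of [13] and the Kuzmin disk. By Theorem 3, it also covers an equilibrium with any prescribed bounded integrable profile, including discontinuous profiles and profiles of unbounded support. As in [13], the perturbations lie in the plane. We do not treat equilibria that depend on angular momentum.

### 1.4 Method

We slice $f$ into level sets and apply the reduction of [13] to each slice. Because velocity space is two-dimensional, the reduced kinetic energy of a slice is quadratic in its density. This has two consequences.

First, each slice of an equilibrium has a density that is a superposition of uniform disks, and the energy is convex in their inverse radii. This gives uniqueness. The convexity is a variant of the one found by Delgadino, Yan and Yao [8] for aggregation–diffusion equations.

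Second, the Beurling transform maps mass-preserving radial perturbations of a slice to perturbations of angular frequency two, and preserves the second variation of the energy. This gives a flat Antonov inequality. A similar coincidence between frequencies zero and two occurs in the sloshing problem for a circular aperture [15].

We also use rearrangement with respect to the particle energy [1, 18], moving planes in integral form [7], the compactness argument of Burchard and Guo [5], and the local-to-global scheme of Bianchi and Egnell [3].

## 2. Preliminaries

The Hardy–Littlewood–Sobolev inequality [20] and interpolation give
$$
\big\||x|^{-1}*\sigma\big\|_4\le C\|\sigma\|_{4/3},\qquad D(\sigma)=c\int\frac{|\hat\sigma|^2}{|\xi|}\,d\xi\le C\|\sigma\|_{4/3}^2\le C\|\sigma\|_1\|\sigma\|_2. \tag{2.1}
$$
In particular $D^{1/2}$ is a norm on $L^{4/3}$. For complex functions, $D$ denotes the Hermitian extension.

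For $f\ge0$ we have
$$
\|\rho_f\|_{4/3}\le C\|f\|_{3/2}^{3/4}K(f)^{1/4}, \tag{2.2}
$$
$$
\|\rho_f\|_2^2\le4\pi\|f\|_\infty K(f). \tag{2.3}
$$
To get (2.2), split the $v$-integral at $|v|=R$, optimize in $R$, and use Hölder's inequality in $x$. Inequality (2.3) is the bathtub principle in $v$. It is an equality for the indicator of a set whose $v$-sections are disks centered at $0$.

**Lemma 5.** *Suppose $\sigma_n\rightharpoonup\sigma$ in $L^2(\mathbb R^2)$ and $\lim_{R\to\infty}\limsup_n\|\sigma_n\|_{L^{4/3}(|x|>R)}=0$. Then $D(\sigma_n-\sigma)\to0$.*

*Proof.* On $L^2(|x|<R)$, the operator with kernel $1/|x-y|$ is a norm limit of operators with bounded kernels, so it is compact. Hence $D((\sigma_n-\sigma)1_{|x|<R})\to0$. The rest is controlled by (2.1). ∎

By (2.1), the tail condition holds for sequences that are bounded in $L^2$ and tight in $L^1$.

### Layers

Fix $h$ as in Theorem 3; when $Q$ is given, take $h=Q$. Put
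$$
b=\|h\|_\infty,\qquad \mu(s)=|\{h>s\}|,\qquad M=\int_0^b\mu(s)\,ds,\qquad w(s)=1+\mu(s).
$$
For $0<s<b$ we have $0<\mu(s)<\infty$. The function $w$ is nonincreasing and integrable on $(0,b)$.

Let $\sigma\in L^1\cap L^2(\mathbb R^2)$ be nonnegative and nonzero. Put $\psi=|x|^{-1}*\sigma$ and $E=\frac12|v|^2-\psi$. Then $\psi\in L^4$ and $\psi\ge c/(1+|x|)$, so $\int\psi=\infty$. Hence for every $a>0$ there is a unique $\Lambda(a)>0$ with
$$
|\{E<-\Lambda(a)\}|=2\pi\int(\psi-\Lambda(a))_+\,dx=a. \tag{2.4}
$$
For $0<s<b$ define
$$
\lambda_s=\Lambda(\mu(s)),\qquad A_s=\{E<-\lambda_s\},\qquad p_s=\int1_{A_s}\,dv=2\pi(\psi-\lambda_s)_+,
$$
$$
P_s=\{\psi>\lambda_s\},\qquad \Omega_s=\{\psi>\lambda_s/2\},\qquad Q[\sigma]=\int_0^b1_{A_s}\,ds .
$$
The sets $A_s$ decrease in $s$ and have measure $\mu(s)$. So $Q[\sigma]$ is a nonincreasing function of $E$ that is equimeasurable with $h$.

From $\|p_s\|_2^2\le2\pi\int\psi p_s\le C\mu(s)^{1/2}\|p_s\|_2^{1/2}$ we get $\|p_s\|_2^2\le C\mu(s)^{2/3}$. Therefore
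$$
K(Q[\sigma])=\frac1{4\pi}\int_0^b\|p_s\|_2^2\,ds<\infty. \tag{2.5}
$$

We shall often use the bound
$$
\lambda_s^{-1}+|\Omega_s|^{1/2}\le Cw(s). \tag{2.6}
$$
To prove it, note that for small $\lambda_s$ the lower bound on $\psi$ gives $\mu(s)\ge2\pi\lambda_s|\{\psi>2\lambda_s\}|\ge c/\lambda_s$. Also $\int_\Omega\psi\le2\|\sigma\|_1(\pi|\Omega|)^{1/2}$ for every measurable $\Omega$, which gives $|\Omega_s|^{1/2}\le C/\lambda_s$.

The level sets of $E$ are null, and a sublevel set of $E$ of finite positive measure is determined by that measure. Consequently:

> *A nonzero $Q\in X_+\cap L^\infty$ is a monotone equilibrium equimeasurable with $h$ if and only if $Q=Q[\rho_Q]$.*

## 3. Symmetry and uniqueness

In this section $Q$ is a monotone equilibrium equimeasurable with $h$. We put $\rho=\rho_Q$ and use the notation above with $\sigma=\rho$. Then
$$
\rho=\int_0^bp_s\,ds=G(\psi),\qquad G(z)=2\pi\int_0^b(z-\lambda_s)_+\,ds .
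$$
Define
$$V=2\pi\int_0^b1_{P_s}\,ds .$$
By (2.6) and Minkowski's inequality, $V\in L^2\cap L^\infty$.

Since $\rho\in L^2$, the Fourier transform gives $\nabla\psi\in L^2$. Hence
$$
\nabla\rho=V\nabla\psi\in L^1\cap L^2. \tag{3.1}
$$
Thus $\rho\in L^1\cap L^3$ by Sobolev embedding, and $\psi$ is continuous and tends to $0$ at infinity.

Moreover $Q$ is a stationary distributional solution of (1.1). Indeed $E\in H^1_{\rm loc}$, so smooth functions of $E$ solve the stationary Vlasov equation by the chain rule, and $Q$ is a bounded a.e. limit of such functions.

### Angular modes

In polar coordinates, for $\ell\in\mathbb Z$,
$$
|x|^{-1}*\big(z(r)e^{i\ell\theta}\big)=e^{i\ell\theta}\int_0^\infty\kappa_{|\ell|}(r,r')z(r')\,r'dr',\qquad
\kappa_\ell(r,r')=\int_0^{2\pi}\frac{\cos\ell\theta\,d\theta}{|r-r'e^{i\theta}|}.
$$
The kernels are symmetric. Write $(1-z)^{-1/2}=\sum_jm_jz^j$; the coefficients $m_j$ are positive and decreasing. For $r'<r$ and $\ell\ge0$,
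$$\kappa_\ell(r,r')=\frac{2\pi}r\sum_{j\ge0}m_jm_{j+\ell}\,(r'/r)^{2j+\ell}.$$
Therefore
$$
\kappa_1>\kappa_2>\kappa_3>\dots>0\qquad(r\ne r'). \tag{3.2}
$$

**Lemma 6.** *After a translation, $\psi$ is radial. The function $\gamma=-\psi'(r)$ is positive a.e. and satisfies*
$$
\gamma(r)=\int_0^\infty\kappa_1(r,r')V(r')\gamma(r')\,r'dr'. \tag{3.3}
$$

*Proof.* Fix a unit vector $e$. Let $\Sigma_\nu=\{x\cdot e>\nu\}$, and let $x^\nu$ be the reflection of $x$ in $\partial\Sigma_\nu$. For $x\in\Sigma_\nu$,
$$
\psi(x)-\psi(x^\nu)=\int_{\Sigma_\nu}\Big(\frac1{|x-y|}-\frac1{|x^\nu-y|}\Big)\big(\rho(y)-\rho(y^\nu)\big)\,dy, \tag{3.4}
$$
and the kernel is positive.

Put $z_\nu(x)=(\psi(x)-\psi(x^\nu))_+1_{\Sigma_\nu}(x)$. The formula $\rho=G(\psi)$ gives $\rho(y)-\rho(y^\nu)\le V(y)z_\nu(y)$ on $\Sigma_\nu$. By (2.1) and Hölder's inequality,
$$
\|z_\nu\|_4\le C\|V\|_{L^2(\{z_\nu>0\})}\|z_\nu\|_4. \tag{3.5}
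$$
Hence $z_\nu=0$ for large $\nu$.

Let $\nu_0$ be the infimum of those $\nu$ for which $z_{\nu'}=0$ for all $\nu'\ge\nu$. It is finite because $\psi$ is positive and vanishes at infinity. By continuity $z_{\nu_0}=0$, so $\rho(y)\le\rho(y^{\nu_0})$ on $\Sigma_{\nu_0}$.

Suppose $\rho$ is not symmetric about $\partial\Sigma_{\nu_0}$. Then (3.4) gives $\psi(x)<\psi(x^{\nu_0})$ throughout $\Sigma_{\nu_0}$. So $1_{\{z_\nu>0\}}\to0$ a.e. as $\nu\to\nu_0$. By dominated convergence and (3.5), $z_\nu=0$ for all $\nu$ near $\nu_0$, which contradicts the definition of $\nu_0$.

Thus $\rho$ and $\psi$ are symmetric about $\partial\Sigma_{\nu_0}$ for every $e$. Translate so that the coordinate axes are lines of symmetry. Then $\psi$ is even. A line of symmetry missing the origin would now make $\psi$ periodic, which is impossible. So $\nu_0=0$ for every $e$, and $\psi$ is radial and nonincreasing.

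Apply $\partial_1+i\partial_2$ to $\psi=|x|^{-1}*\rho$ and use (3.1). This gives (3.3). Since $V\gamma=-\rho'$ is nonnegative and nonzero, (3.3) shows that $\gamma>0$ a.e. ∎

In particular $\psi$ is strictly decreasing in $r$, and $P_s$ and $\Omega_s$ are centered disks.

For $\alpha>0$ let
$$\chi_\alpha=\frac{\alpha^2}{\pi}1_{\{|x|<1/\alpha\}},\qquad I(\alpha,\beta)=D(\chi_\alpha,\chi_\beta).$$
Thus $\chi_\alpha$ is the uniform disk of unit mass and radius $1/\alpha$.

**Lemma 7.** *The function $I$ is $C^1$ and concave on $(0,\infty)^2$, and $0\le\partial_1I\le2$.*

*Proof.* The function $I$ is symmetric and homogeneous of degree one. Also $I(\alpha,1)$ is the mean of the continuous function $|x|^{-1}*\chi_1$ over the disk of radius $1/\alpha$. Hence $I\in C^1$.

For $|x|=r\le1$, polar coordinates centered at $x$ give
$$
(|\cdot|^{-1}*\chi_1)(x)=\frac1\pi\int_0^{2\pi}\sqrt{1-r^2\sin^2\theta}\,d\theta=2-\sum_{n\ge1}c_nr^{2n},\qquad c_n>0 .
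$$
Averaging and scaling, we obtain for $\alpha\ge\beta$
$$
I(\alpha,\beta)=2\beta-\sum_{n\ge1}\frac{c_n}{n+1}\,\frac{\beta^{2n+1}}{\alpha^{2n}} .
$$
Each function $\beta^{2n+1}/\alpha^{2n}$ is jointly convex. So $I$ is concave on $\{\alpha\ge\beta\}$, and by symmetry on $\{\alpha\le\beta\}$. Being $C^1$, it is concave on the whole quadrant.

Finally, the potential of $\chi_\alpha$ is at most its central value $2\alpha$, so $0<I\le2\alpha$. Positivity and concavity in $\alpha\in(0,\infty)$ give $0\le\partial_1I\le I/\alpha\le2$. ∎

**Proposition 8.** *Two equimeasurable monotone equilibria are translates of each other.*

*Proof.* Center $Q$ as in Lemma 6. For $a>0$, let $1/\alpha(a)$ be the radius of the disk $\{\psi>\Lambda(a)\}$. Differentiating (2.4) gives $-\Lambda'(a)=\alpha(a)^2/(2\pi^2)$. Therefore
$$
p_s=2\pi\int_{\lambda_s}^{\psi(0)}1_{\{\psi>\lambda\}}\,d\lambda=\int_0^{\mu(s)}\chi_{\alpha(a)}\,da .
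$$
Integrating in $s$, we get
$$
\rho=\int_0^\infty q(a)\chi_{\alpha(a)}\,da,\qquad q(a)=|\{s\in(0,b):\mu(s)>a\}|. \tag{3.6}
$$
The weight $q$ depends only on $h$. We have $\int q=M$ and $\int q\alpha=\psi(0)/2<\infty$.

By (2.4), for every $\beta>0$,
$$
\frac{a\beta^2}{2\pi^2}-\int\psi\chi_\beta
=\frac{\beta^2}\pi\Big[\int(\psi-\Lambda(a))_+-\int_{|x|<1/\beta}(\psi-\Lambda(a))\Big]-\Lambda(a)\ \ge\ -\Lambda(a),
$$
with equality at $\beta=\alpha(a)$. By (3.6), $\int\psi\chi_\beta=\int q(a')I(\beta,\alpha(a'))\,da'$. Since $\partial_1I$ is bounded, we may differentiate under the integral at the minimum point:
$$
\frac{a\,\alpha(a)}{\pi^2}=\int_0^\infty q(a')\,\partial_1I\big(\alpha(a),\alpha(a')\big)\,da'. \tag{3.7}
$$

Let $\alpha_1,\alpha_2$ belong to two centered equilibria with the same $q$. Subtract their equations (3.7), multiply by $q(\alpha_1-\alpha_2)$, and integrate. All integrals converge absolutely, because $\partial_1I$ is bounded and $q,q\alpha_j\in L^1$. With $Z_j=(\alpha_j(a),\alpha_j(a'))$, the symmetry of $I$ gives
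$$
\frac1{\pi^2}\int a\,q\,(\alpha_1-\alpha_2)^2\,da
=\frac12\iint q(a)q(a')\,\big(\nabla I(Z_1)-\nabla I(Z_2)\big)\cdot(Z_1-Z_2)\,da\,da'.
$$
The right side is nonpositive by concavity. So $\alpha_1=\alpha_2$ a.e. on $\{q>0\}$, and the two densities agree by (3.6). Since $Q=Q[\rho_Q]$, the equilibria agree. ∎

## 4. The layered variational problem

For $u=(u_s)\in L^2((0,b)\times\mathbb R^2)$, let $\|u\|$ be its $L^2$ norm and put $\bar u=\int_0^bu_s\,ds$. The bar always has this meaning. Define
$$
\mathcal R=\Big\{u\in L^2:\ u\ge0,\ \int u_s\,dx\le\mu(s)\text{ for a.e. }s\Big\},\qquad
J(u)=\frac{\|u\|^2}{4\pi}-\frac12D(\bar u).
$$
The set $\mathcal R$ is convex and closed, hence weakly closed. On $\mathcal R$ we have $\|\bar u\|_1\le M$ and $\|\bar u\|_2\le\sqrt b\,\|u\|$. Thus
$$
D(\bar u)\le C\|u\|,\qquad J(u)\ge\frac{\|u\|^2}{4\pi}-C\|u\|. \tag{4.1}
$$
Also $\inf_{\mathcal R}J<0$. Indeed, $u_s=\min(\mu(s),1)\chi_\alpha$ has $J(u)=c_1\alpha^2-c_2\alpha$ with $c_1,c_2>0$.

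Let $\sigma,\psi,\lambda_s$ and $p=(p_s)\in\mathcal R$ be as in Section 2. For $u\in\mathcal R$ put
$$
e_s(u)=\int\Big[\frac{u_s^2-p_s^2}{4\pi}-\psi\,(u_s-p_s)\Big]dx,\qquad e(u)=\int_0^be_s(u)\,ds .
$$
Since $p_s/(2\pi)-\psi=(\lambda_s-\psi)_+-\lambda_s$, we have
$$
e_s(u)=\frac1{4\pi}\|u_s-p_s\|_2^2+\int(\lambda_s-\psi)_+u_s\,dx+\lambda_s\Big(\mu(s)-\int u_s\,dx\Big). \tag{4.2}
$$
All three terms are nonnegative. Expanding $D$ about $\sigma$ gives
$$
J(u)-J(p)=e(u)-\tfrac12D(\bar u-\sigma)+\tfrac12D(\bar p-\sigma). \tag{4.3}
$$

**Proposition 9.** *There is a monotone equilibrium $Q$ equimeasurable with $h$. Its layers $p$ minimize $J$ on $\mathcal R$, and $J(p)=H(Q)$. Every minimizing sequence $u^n$ satisfies $D(\bar u^n-\rho_Q)\to0$ after translations and passage to a subsequence.*

*Proof.* **Step 1: minimizers are equilibria.** Let $u$ be a minimizer. Then $\bar u\ne0$, and we may take $\sigma=\bar u$ in (4.3). This gives
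$$0\ge J(u)-J(p)\ge e(u)\ge\frac{\|u-p\|^2}{4\pi}.$$
So $u=p$, and $Q[\sigma]$ has density $\sigma$. Thus $Q[\sigma]$ is a monotone equilibrium, $\int\bar u=M$, and $J(u)=H(Q[\sigma])$ by (2.5). By Proposition 8, any two minimizers are translates of each other.

**Step 2: existence.** Let $u^n$ be a minimizing sequence. It is bounded by (4.1). Replace each layer by its symmetric decreasing rearrangement, obtaining $u^{n*}\in\mathcal R$ with the same norm. Put $\sigma_n=\int_0^bu_s^{n*}ds$.

Define $D_R(\sigma)=\iint_{|x-y|<R}\sigma(x)\sigma(y)\,dx\,dy$, so that $D=\int_0^\infty D_R\,R^{-2}dR$. The Riesz rearrangement inequality [20], applied to each pair of layers, gives $D_R(\bar u^n)\le D_R(\sigma_n)$. Hence $u^{n*}$ is also minimizing, and
$$
\int_0^\infty\big(D_R(\sigma_n)-D_R(\bar u^n)\big)\frac{dR}{R^2}\to0, \tag{4.4}
$$
with a nonnegative integrand.

Pass to a subsequence along which $u^{n*}$ converges weakly. Since $\sigma_n\le M/(\pi|x|^2)$, Lemma 5 applies, and the limit is a minimizer. By Step 1, the weak limit $\sigma_\infty$ of $\sigma_n$ has mass $M$.

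**Step 3: compactness.** Restricting (4.4) to $L<R<2L$ and using monotonicity in $R$, we find $D_{2L}(\bar u^n)\ge D_L(\sigma_n)-o(1)$. Hence, for every $L>0$,
$$
M\sup_y\int_{|x-y|<2L}\bar u^n\,dx\ \ge\ D_{2L}(\bar u^n)\ \ge\ \Big(\int_{|x|<L/2}\sigma_\infty\Big)^2-o(1).
$$
So for each $\varepsilon\in(0,M/2)$ there is a radius such that, for large $n$, some disk of that radius carries $\bar u^n$-mass greater than $M-\varepsilon$. Any two such disks intersect, because the total mass is at most $M$.

Translate $u^n$ so that the disk for $\varepsilon=M/4$ is centered at the origin. Then $\bar u^n$ is tight. By Lemma 5, along a subsequence $u^n$ converges weakly to a minimizer $u$, with $D(\bar u^n-\bar u)\to0$. Step 1 finishes the proof. ∎

Lemma 6 and Propositions 8 and 9 prove **Theorem 3**.

From now on $Q$ is an arbitrary monotone equilibrium, centered at the origin, with $h=Q$ and $\sigma=\rho=\rho_Q$. By uniqueness, Proposition 9 applies to this $Q$. Since $\bar p=\rho$, identity (4.3) becomes
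$$
0\le J(u)-J(p)=e(u)-\tfrac12D(\bar u-\rho),\qquad u\in\mathcal R. \tag{4.5}
$$

## 5. A flat Antonov inequality

Let $\mathcal T$ be the space of complex $\tau\in L^2((0,b)\times\mathbb R^2)$ such that, for a.e. $s$,
$$\tau_s=0\ \text{ outside }P_s,\qquad \int\tau_s\,dx=0 .$$
By (2.6), $\|\tau_s\|_{4/3}\le Cw(s)^{1/2}\|\tau_s\|_2$. So $\tau\mapsto\bar\tau$ is bounded from $\mathcal T$ to $L^{4/3}\cap L^2$.

**Proposition 10.** *Every $\tau\in\mathcal T$ satisfies $2\pi D(\bar\tau)\le\|\tau\|^2$. Equality implies $\bar\tau\in\operatorname{span}\{\partial_1\rho,\partial_2\rho\}$.*

*Proof.* The space $\mathcal T$ and both quadratic forms are rotation invariant. Both sides therefore split into sums over angular frequencies $\ell$, and it suffices to treat a single frequency.

**Case $\ell\ne0$.** We compare with the translation mode, as in the classical Antonov–Lebovitz theorem [4]. Write $\bar\tau=z(r)e^{i\ell\theta}$. By Cauchy–Schwarz in $s$,
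$$|\bar\tau|^2\le\frac V{2\pi}\int_0^b|\tau_s|^2ds .$$
So $z=0$ where $V=0$, and
$$
\|\tau\|^2\ge2\pi\int_{\{V>0\}}\frac{|z|^2}V\,dx. \tag{5.1}
$$
Write $z=V\gamma\zeta$ on $\{V>0\}$. Expanding the square and using (3.3) gives
$$
\int_{\{V>0\}}\frac{|z|^2}V\,dx-D(ze^{i\theta})
=\pi\iint\kappa_1(r,r')\,(V\gamma)(r)\,(V\gamma)(r')\,|\zeta(r)-\zeta(r')|^2\,rr'\,dr\,dr'\ge0. \tag{5.2}
$$
For $|\ell|=1$ this proves the inequality. Equality forces $\zeta$ to be constant, and then $\bar\tau$ is a multiple of $(\partial_1\pm i\partial_2)\rho$ by (3.1).

For $|\ell|\ge2$ and $z\ne0$, (3.2) gives $D(ze^{i\ell\theta})<D(|z|e^{i\theta})$. Applying (5.2) to $|z|$ and using (5.1), we get strict inequality. So equality forces $\bar\tau=0$.

**Case $\ell=0$.** Let $S$ be the Fourier multiplier $(\xi_1+i\xi_2)^2/|\xi|^2$, the Beurling transform up to conjugation. Its symbol has modulus one, so $S$ preserves both the $L^2$ norm and $D$.

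The function $\tau_s$ is radial, has mean zero, and vanishes outside the disk $P_s$. By Newton's theorem, its logarithmic potential $\varphi_s=\frac1{2\pi}\log|\cdot|*\tau_s$ also vanishes outside $P_s$. Thus $\varphi_s\in H^2(\mathbb R^2)$, and
$$
S\tau_s=(\partial_1+i\partial_2)^2\varphi_s=\Big(\varphi_s''-\frac{\varphi_s'}r\Big)e^{2i\theta}
$$
vanishes outside $P_s$.

So $(S\tau_s)$ is an element of $\mathcal T$ of frequency $2$. Its norm is $\|\tau\|$ and its $s$-integral is $S\bar\tau$. The previous case gives
$$2\pi D(\bar\tau)=2\pi D(S\bar\tau)\le\|\tau\|^2,$$
with equality only if $\bar\tau=0$. ∎

## 6. Nonlinear coercivity

**Proposition 11.** *There is $C$ such that every $u\in\mathcal R$ has a translate $\tilde u_s=u_s(\cdot+y)$ with*
$$e(\tilde u)\le C\big(J(u)-J(p)\big).$$

*Proof.* Suppose not. Then there are $u^n\in\mathcal R$ such that every translate of $u^n$ has $e>n\Delta_n$, where $\Delta_n=J(u^n)-J(p)\ge0$. By (4.1) and (4.5), $e(u^n)\le C(1+\Delta_n)$. Hence $\Delta_n\to0$. By Proposition 9 we may assume $D(\bar u^n-\rho)\to0$.

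**Step 1: normalization.** The function $y\mapsto D(\bar u^n-\rho(\cdot-y))$ is $C^1$ by (3.1), and tends to $D(\bar u^n)+D(\rho)$ at infinity. For large $n$ it therefore attains its minimum. Translate $u^n$ so that the minimum is at $y=0$. We still have $D(\bar u^n-\rho)\to0$, and now
$$
D(\bar u^n-\rho,\partial_j\rho)=0,\qquad j=1,2. \tag{6.1}
$$
Put
$$
\varepsilon_n=e(u^n)^{1/2}>0,\qquad \tau^n=\frac{u^n-p}{\varepsilon_n},\qquad \eta_n(s)=\frac{e_s(u^n)}{\varepsilon_n^2}.
$$
Then $\int_0^b\eta_n=1$. By (4.5), $\varepsilon_n\to0$ and
$$
D(\bar\tau^n)=2-2\Delta_n/\varepsilon_n^2\to2. \tag{6.2}
$$
By (4.2),
$$
\|\tau_s^n\|_2^2\le4\pi\eta_n(s),\qquad
\int(\lambda_s-\psi)_+|\tau^n_s|\,dx+\lambda_s\Big|\int\tau_s^n\,dx\Big|\le\varepsilon_n\eta_n(s). \tag{6.3}
$$
Pass to a subsequence with $\tau^n\rightharpoonup\tau$. Then $\|\tau\|^2\le4\pi$.

**Step 2: tails.** Outside $\Omega_s$ we have $\lambda_s-\psi\ge\lambda_s/2$ and $\tau_s^n=u_s^n/\varepsilon_n$. So (6.3) and (2.6) give
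$$
\|\tau_s^n\|_{L^1(\Omega_s^c)}\le\min\Big\{\frac{2\varepsilon_n\eta_n(s)}{\lambda_s},\frac{\mu(s)}{\varepsilon_n}\Big\}\le Cw(s)\,\eta_n(s)^{1/2}. \tag{6.4}
$$
By Cauchy–Schwarz and (2.6), the last bound also holds for $\|\tau_s^n\|_{L^1(\Omega_s)}$. Interpolating with the $L^2$ bound in (6.3), we get
$$
\|\tau_s^n\|_{4/3}\le C\big(w(s)\eta_n(s)\big)^{1/2},\qquad
\|\tau_s^n\|_{L^{4/3}(\Omega_s^c)}\le C\big(\varepsilon_nw(s)\big)^{1/2}\eta_n(s)^{3/4}.
$$
Fix $s_0\in(0,b)$. Use the first estimate for $s<s_0$. Use the second for $s>s_0$, where $\Omega_s\subset\Omega_{s_0}$. This gives
$$
\|\bar\tau^n\|_{L^{4/3}(\Omega_{s_0}^c)}\le C\Big(\int_0^{s_0}w\Big)^{1/2}+C\big(\varepsilon_nw(s_0)\big)^{1/2}.
$$
Since $\Omega_{s_0}$ is bounded and $w\in L^1$, Lemma 5 applies, and $D(\bar\tau^n-\bar\tau)\to0$. By (6.1) and (6.2),
$$
D(\bar\tau)=2,\qquad D(\bar\tau,\partial_j\rho)=0\quad(j=1,2). \tag{6.5}
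$$

**Step 3: $\tau\in\mathcal T$.** By (6.3), $(\lambda_s-\psi)_+\tau_s^n\to0$ in $L^1(ds\,dx)$. So $\tau_s=0$ where $\psi<\lambda_s$. The set $\{\psi=\lambda_s\}$ is a circle, so $\tau_s=0$ a.e. outside $P_s$.

For $s>s_0$, (6.3) and (6.4) give
$$\Big|\int_{\Omega_s}\tau_s^n\,dx\Big|\le\frac{3\varepsilon_n\eta_n(s)}{\lambda_{s_0}}.$$
Test the weak convergence against $\zeta(s)1_{\Omega_s}(x)$, with $\zeta$ bounded and supported in $(s_0,b)$. Since $s_0$ is arbitrary, this shows $\int\tau_s\,dx=0$ for a.e. $s$.

**Step 4: contradiction.** We have $2\pi D(\bar\tau)=4\pi\ge\|\tau\|^2$. So equality holds in Proposition 10, and $\bar\tau\in\operatorname{span}\{\partial_1\rho,\partial_2\rho\}$. This contradicts (6.5). ∎

We now return to phase space. Call $g\in X_+$ *layered* if $g=\int_0^bg_s\,ds$ for a jointly measurable family with
$$0\le g_s\le1,\qquad \iint g_s\,dx\,dv\le\mu(s).$$
The layers need not be indicators or be nested.

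**Proposition 12.** *If $g$ is layered, then $\Delta=H(g)-H(Q)\ge0$. Moreover there is $y$ such that*
$$
N(g-Q_y)\le C\big(\sqrt\Delta+\Delta\big), \tag{6.6}
$$
$$
\|g-Q_y\|_1\le2\int_0^{s_0}\mu(s)\,ds+Cw(s_0)\sqrt\Delta\qquad\text{for all }s_0\in(0,b). \tag{6.7}
$$
*The constant $C$ depends only on $Q$.*

*Proof.* Put $u_s=\rho_{g_s}$. By (2.3), $m:=K(g)-\|u\|^2/(4\pi)\ge0$. So $u\in\mathcal R$, and
$$\Delta=J(u)-J(p)+m\ge0 .$$
Translate $g$ so that Proposition 11 holds with $y=0$. Define
$$
d_s=\iint E\,(g_s-1_{A_s})=\iint|E+\lambda_s|\,|g_s-1_{A_s}|+\lambda_s\Big(\mu(s)-\iint g_s\Big).
$$
Both terms on the right are nonnegative, and
$$
\int_0^bd_s\,ds=e(u)+m\le C\Delta. \tag{6.8}
$$

Let $n_s(x)=\int|g_s-1_{A_s}|\,dv$. For every $x$ and every $\eta>0$, the set $\{v:|E+\lambda_s|<\eta\}$ has area at most $4\pi\eta$. Hence
$$n_s(x)\le4\pi\eta+\frac1\eta\int|E+\lambda_s|\,|g_s-1_{A_s}|\,dv .$$
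Optimizing in $\eta$ for each $x$ gives $\|n_s\|_2^2\le16\pi d_s$.

For $x\notin\Omega_s$ we have $E+\lambda_s\ge\lambda_s/2$ and $1_{A_s}=0$. So $\int_{\Omega_s^c}n_s\le\min\{2d_s/\lambda_s,\mu(s)\}$. Together with (2.6), these bounds give
$$
\|n_s\|_1\le Cw(s)\,d_s^{1/2},\qquad \|n_s\|_{4/3}\le C\big(w(s)d_s\big)^{1/2}. \tag{6.9}
$$
Since $\rho_{|g-Q|}\le\bar n$ and $w\in L^1$, (6.8) and Cauchy–Schwarz give
$$\|\rho_{|g-Q|}\|_{4/3}\le\|\bar n\|_{4/3}\le C\sqrt\Delta .$$
Since $\frac12|v|^2\le|E+\lambda_s|+\psi$, we also have
$$
K(|g-Q|)\le\int_0^bd_s\,ds+\|\psi\|_4\|\bar n\|_{4/3}\le C\big(\Delta+\sqrt\Delta\big).
$$
This proves (6.6). For (6.7), use $\|n_s\|_1\le2\mu(s)$ when $s<s_0$, and (6.9) when $s>s_0$. ∎

## 7. Proofs of Theorems 1 and 2 and Corollary 4

We use the Calderón–Ryff theorem ([6]; see [2, Ch. 3, §2]):

> *If $f,h\in L^1(\mathbb R^4)$ are nonnegative and $f\prec h$, then $f=Th$ for some positivity-preserving linear operator $T$ that is a contraction on $L^1$ and on $L^\infty$, and hence on every $L^p$.*

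Let $T$ be such an operator and let $0\le h_1\le Q$. As a Bochner integral in $L^1$,
$$Th_1=\int_0^bT1_{\{h_1>s\}}\,ds .$$
The integrand takes values in $[0,1]$ and has mass at most $\mu(s)$. So $Th_1$ is layered whenever its kinetic energy is finite.

### Proof of Theorem 2

If $g\in X_+$ and $g\prec Q$, then $g=TQ$ is layered, and Proposition 12 gives the inequality.

For optimality take $g(x,v)=Q(x,v-\xi)$. This function is equimeasurable with $Q$ and has $\Delta=M|\xi|^2/2$. Fix $\zeta\in C_c(\mathbb R^2)$ with $\zeta\ge0$ and $\int\zeta\rho>0$. Since $Q_y$ is even in $v$, for every $y$ we have
$$
|\xi|\int\zeta\rho=\Big|\iint\zeta(x)\,v\,(g-Q_y)\Big|\le\iint\zeta\,(1+|v|^2)\,|g-Q_y|\le C_\zeta\,N(g-Q_y).
$$
Thus $\inf_yN(g-Q_y)\ge c\sqrt\Delta$ for all $\xi$. ∎

### Proof of Theorem 1

Write $f^0=f(0)$ and $f=f(t)$. By (2.1), (2.2) and (1.2),
$$H(f)\le H(f^0)\le H(Q)+C\delta .$$
Choose $T$ with $f=Tf^0$, and split
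$$
f=g+\tilde g,\qquad g=T\min(f^0,Q),\qquad \tilde g=T(f^0-Q)_+ .
$$
Both parts lie between $0$ and $f$. So $g$ is layered, and $\|\tilde g\|_1+\|\tilde g\|_{3/2}\le\delta$.

Since $\|f\|_{3/2}\le\|f^0\|_{3/2}\le C$, the energy bound and (2.2) give $K(f)\le C+CK(f)^{1/2}$. Hence $K(f)$ and $\|\rho_f\|_{4/3}$ are bounded by a constant depending only on $Q$. By (2.2) and Young's inequality,
$$
\begin{aligned}
H(f)&=H(g)+K(\tilde g)-\tfrac12D(\rho_{\tilde g},\rho_f+\rho_g)\\
&\ge H(g)+K(\tilde g)-C\delta^{3/4}K(\tilde g)^{1/4}\\
&\ge H(g)+\tfrac12K(\tilde g)-C\delta .
\end{aligned}
$$
Proposition 12 gives $H(g)\ge H(Q)$. We conclude that
$$0\le H(g)-H(Q)\le C\delta,\qquad K(\tilde g)\le C\delta .$$
In particular $N(\tilde g)+\|\tilde g\|_X\le C\delta$.

Take $y$ from Proposition 12. Then (6.6) gives $N(f-Q_y)\le C\sqrt\delta$, and (6.7) gives
$$
\|g-Q_y\|_1\le\omega_1(\delta):=\inf_{0<s_0<b}\Big(2\int_0^{s_0}\mu+Cw(s_0)\sqrt\delta\Big).
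$$
Since $\mu\in L^1$, we have $\omega_1(\delta)\to0$ as $\delta\to0$. Since $|g-Q_y|\le b$, we also have $\|g-Q_y\|_{3/2}\le b^{1/3}\omega_1(\delta)^{2/3}$. This proves the estimate in $X$.

If $Q$ has compact support, then $w$ is bounded and $\omega_1(\delta)\le C\sqrt\delta$. This gives the last assertion. ∎

### Proof of Corollary 4

Let $\Phi$ be as in (1.3), and let $Q$ be one of the minimizers of [13], with mass $M$. By [13, Theorem 2.3],
$$Q=(\Phi')^{-1}\big((E_0-E)_+\big),$$
with $K(Q)<\infty$ and $\rho\in L^{4/3}$. Finite mass forces $E_0\le0$.

From $\Phi'(f)\ge\Phi(f)/f$ and (1.3) we get $Q\le C(1+\psi^k)$ and $\rho\le C(1+\psi^{k+1})$. Since $\psi\in L^4$ and $\rho\in L^1$, it follows that $\rho\in L^{4/(k+1)}$. As $4/(k+1)>2$, the function $\psi$ is bounded, and so is $Q$. Thus $Q$ is a monotone equilibrium.

Put
$$
H_\Phi(f)=H(f)+\iint\Phi(f),\qquad d_\Phi(f)=\iint\big[\Phi(f)-\Phi(Q)+(E-E_0)(f-Q)\big].
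$$
For $f$ of mass $M$,
$$
H_\Phi(f)-H_\Phi(Q)=d_\Phi(f)-\tfrac12D(\rho_f-\rho). \tag{7.1}
$$
In sequential form, the assertion is the following. Let $f_n$ be classical solutions of mass $M$ with $d_\Phi(f_n(0))+D(\rho_{f_n(0)}-\rho)\to0$, and let $t_n$ be arbitrary times of existence. Then suitable translates $g_n$ of $f_n(t_n)$ satisfy
$$
\|g_n-Q\|_{1+1/k}+d_\Phi(g_n)+D(\rho_{g_n}-\rho)\to0. \tag{7.2}
$$
It suffices to prove this along a subsequence.

The integrand of $d_\Phi$ is nonnegative, strictly convex in $f$, and zero at $f=Q$. So we may assume $f_n(0)\to Q$ a.e. By (7.1), the integrals of
$$(1+\tfrac12|v|^2)f_n(0)+\Phi(f_n(0))$$
converge to the corresponding integral for $Q$. By Scheffé's lemma these functions converge in $L^1$. Since $f^{1+1/k}\le C(f+\Phi(f))$, we obtain $f_n(0)\to Q$ in $X$ and in $L^{1+1/k}$.

Theorem 1 now gives translates $g_n\to Q$ in $X$, so $D(\rho_{g_n}-\rho)\to0$. Conservation of $H_\Phi$ and (7.1) give $d_\Phi(g_n)\to0$. Finally,
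$$\|g_n\|_{1+1/k}=\|f_n(0)\|_{1+1/k}\to\|Q\|_{1+1/k}.$$
Hence $g_n\to Q$ in $L^{1+1/k}$ weakly, and then strongly by uniform convexity. This proves (7.2). ∎

## 8. Global admissible solutions

The following standard construction shows that Theorem 1 applies for all $t\ge0$ to every bounded perturbation.

**Proposition 13.** *For every $f^0\in X_+\cap L^\infty$, system (1.1) has an admissible distributional solution on $[0,\infty)$ that is weakly continuous in $L^2$ and satisfies $f(0)=f^0$.*

*Proof.* Replace $|x|^{-1}$ by $W_\varepsilon=(|x|^2+\varepsilon^2)^{-1/2}$, and let $D^\varepsilon$ be the corresponding quadratic form. Since $\nabla W_\varepsilon$ is bounded and Lipschitz, the regularized system has a global solution $f_\varepsilon$ [11]. It is the transport of $f^0$ by a measure-preserving flow, and it conserves $K-\frac12D^\varepsilon$.

Since $0\le W_\varepsilon\le|x|^{-1}$,
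$$
H(f_\varepsilon(t))\le K(f^0)-\tfrac12D^\varepsilon(\rho_{f^0})\longrightarrow H(f^0)\qquad(\varepsilon\to0). \tag{8.1}
$$
By (2.2) and (2.3), $K(f_\varepsilon(t))$ and $\|\rho_{f_\varepsilon(t)}\|_2$ are bounded uniformly in $\varepsilon$ and $t$. Since $\widehat{W_\varepsilon}=2\pi e^{-\varepsilon|\xi|}/|\xi|$, the force fields are bounded in $L^2$ as well.

The equation then shows that $t\mapsto\iint f_\varepsilon(t)\zeta$ is uniformly Lipschitz for each $\zeta\in C_c^\infty(\mathbb R^4)$. So along a subsequence, $f_\varepsilon(t)\rightharpoonup f(t)$ in $L^2$ for every $t$, with $f$ weakly continuous. By the kinetic energy bound, the densities converge weakly in $L^2$ to $\rho_{f(t)}$. Hence the force fields converge weakly in $L^2$ to $\nabla\psi_{f(t)}$.

The mass-weighted displacement of the particles up to time $t$ is at most $\int_0^t\iint|v|f_\varepsilon\le Ct$. So the densities are tight at each time, and Lemma 5 gives $D(\rho_{f_\varepsilon(t)})\to D(\rho_{f(t)})$. The functionals $K(f)$ and $\iint(f-s)_+$ are weakly lower semicontinuous on nonnegative functions. With (8.1), this proves (1.2).

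It remains to pass to the limit in the nonlinear term. We have
$$(\partial_t+v\cdot\nabla_x)f_\varepsilon=\operatorname{div}_vG_\varepsilon,\qquad G_\varepsilon=-f_\varepsilon\,\nabla W_\varepsilon*\rho_{f_\varepsilon},$$
with $f_\varepsilon$ and $G_\varepsilon$ bounded in $L^2_{\rm loc}$. Under these conditions, the averaging lemma of DiPerna and Lions [10] states that $\int f_\varepsilon\zeta(v)\,dv$ is relatively compact in $L^2_{\rm loc}((0,\infty)\times\mathbb R^2)$ for each $\zeta\in C_c^\infty(\mathbb R^2)$; see also [16]. These averages therefore converge strongly, and their products with the weakly convergent force fields converge in distributions. So $f$ solves (1.1). ∎
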